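\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumerate,a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\newtheorem*{SWtheorem}{Slaman--Wehner Theorem}
\newtheorem*{GMStheorem}{Greenberg--Montalb\'an--Slaman Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\om}{\omega}
\newcommand{\w}{{}^\wedge}
\newcommand{\set}{;\ }
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Seq}{\operatorname{Seq}}
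\newcommand{\Set}{\operatorname{Set}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{The non-arithmetical degrees form a degree spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a countable structure which has a copy recursive in a set $X$ if and only if $X$ is not arithmetical. More generally, let $\lambda$ be a recursive limit ordinal. We prove that the degrees which lie below no $0^{(\beta)}$, $\beta<\lambda$, form the degree spectrum of a structure exactly when $\lambda=\om$ or $\lambda=\om^\gamma$ with $\gamma$ a limit ordinal. The proofs adapt the scheme by which Holick\'y and Zelen\'y, following Harrington, excluded a quantitative Luzin--Novikov theorem. We apply Harrington's construction to strategies in back-and-forth games instead of trees.
\end{abstract}

\maketitle

\section{Main result}

We ask which initial parts of the hyperarithmetical hierarchy can be the exact set of oracles that fail to compute a given structure. Our structures are countably infinite and have a recursive relational language. A \emph{copy} of $\cA$ is an isomorphic structure with universe $\om$. The \emph{degree spectrum} $\Spec(\cA)$ is the set of Turing degrees which compute the atomic diagram of a copy of $\cA$ (cf.\ Remark~\ref{R:exact}). The two extreme cases are settled by theorems of Slaman \cite{Slaman} and Wehner \cite{Wehner}, and of Greenberg, Montalb\'an, and Slaman \cite{GMS}.

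\begin{SWtheorem}
There is a structure whose degree spectrum consists of all nonzero degrees.
\end{SWtheorem}

\begin{GMStheorem}
There is a structure whose degree spectrum consists of all non-hyperarithmetical degrees.
\end{GMStheorem}

Between these extremes the answers go both ways. Kalimullin \cite{Kalimullin} showed that the degrees not below $0'$ form a spectrum. Andrews, Cai, Kalimullin, Lempp, Miller, and Montalb\'an \cite{Cones} showed that the degrees not below $0^{(n)}$ do not form a spectrum if $2\le n<\om$. These results leave open whether the non-arithmetical degrees form a spectrum; see \cite{Cones} and \cite{Montalban} for the background. To our knowledge this question has not been answered. We answer it, and we decide the same question at every recursive limit level. For a recursive limit ordinal $\lambda$ put
\[
\cI_\lambda=\{\mathbf x\set \mathbf x\le \mathbf 0^{(\beta)}\text{ for some }\beta<\lambda\}.
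\]
Thus $\cI_\om$ is the set of arithmetical degrees.

\begin{theorem}\label{T:arith}
There is a structure $\cA$ whose degree spectrum is the set of all non-arithmetical degrees. Moreover, a single Turing functional computes a copy of $\cA$ from every non-arithmetical set.
\end{theorem}

\begin{theorem}\label{T:limit}
Let $\lambda$ be a recursive limit ordinal. The degrees outside $\cI_\lambda$ form a degree spectrum if and only if $\lambda=\om$ or $\lambda=\om^\gamma$ for a limit ordinal $\gamma$.
\end{theorem}

So after $\om$ the next level with a positive answer is $\om^\om$. In particular, Theorem~\ref{T:arith} cannot be shifted by an infinite number of jumps.

\begin{corollary}\label{C:shift}
Let $\alpha$ be a recursive ordinal. The degrees which are not arithmetical in $0^{(\alpha)}$ form a degree spectrum if and only if $\alpha$ is finite.
\end{corollary}

Our starting point is the paper \cite{HZ} of Holick\'y and Zelen\'y. They first diagonalize at the level of the $\alpha$-th jump, splitting a branch in two as soon as the opponent captures it. Then they bring the example down to a closed set by Harrington's construction \cite{Harrington}. This is a tower of one-jump steps, tied together by the recursion theorem, in which the levels close to a limit level copy longer and longer initial parts of it. Our positive results use a splitting diagonalization of this kind, performed with a high oracle and brought down to recursively enumerable trees. For the negative results we carry out Harrington's construction for strategies.

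Several other ideas are borrowed. Families which omit one object chosen by the opponent come from \cite{Wehner} and \cite{Kalimullin}. Coding jumps by pairs of structures goes back to Ash and Knight \cite{AK}. That one back-and-forth step can carry two quantifiers is shown by Chen, Gonzalez, and Harrison-Trainor \cite{CGH}. Constructions of structures by transfinitely many ``workers'' were developed by Knight \cite{Knight90}. Our games resemble those of Montalb\'an \cite{Game}, and our inverse limit of strategies resembles Martin's inverse limit of coverings \cite{Martin}. The positive answer for $\lambda=\om^\gamma$, $\gamma$ limit, is close to the known results on non-low$_\alpha$ degrees \cite{GHKMMS,GMS}. The main new points are the case $\lambda=\om$ and the negative answer for all remaining $\lambda$.

In Section~\ref{S:proofs} we deduce the theorems from two propositions. Section~\ref{S:jumps} collects standard facts on jumps and category. The first proposition is proved in Section~\ref{S:trees}. In Section~\ref{S:types} we code back-and-forth types by integers, and in Section~\ref{S:Harrington} we prove the second proposition.

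\begin{remark}\label{R:exact}
The spectrum is often defined as the set of degrees \emph{of} copies. By Knight's theorem \cite{Knight86} this set is upward closed unless there is a finite set such that every permutation fixing it pointwise is an automorphism. The structures built below do not have this property. Hence our results hold for both definitions.
\end{remark}

\section{Proof of the main results}\label{S:proofs}

\begin{notation}
We fix a recursive limit ordinal $\lambda$. Ordinals are identified with their codes in the recursive well-ordering of Notation~\ref{N:ordinals}. By $2\xi$ we mean the ordinal product $2\cdot\xi$. So $2(\eta+n)=\eta+2n$ if $\eta$ is zero or limit and $n\in\om$. We abbreviate ``recursively enumerable'' to r.e., and $\Phi_e^Z$ is the $e$-th partial function recursive in $Z$. Finite objects are identified with natural numbers, and $n=\{0,\dots,n-1\}$.
\end{notation}

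\begin{notation}[graphs and trees]
A \emph{graph} is a set with binary relations $\to_l$, $l\in\om$. If $x$ is a vertex of a graph $\cG$, then $\cG|x$ is the graph induced on the vertices reachable from $x$, including $x$. By $\cG^\beta_e$ we denote the graph on $\om$ for which $\{(x,l,y)\set x\to_l y\}$ is the $e$-th set r.e.\ in $0^{(\beta)}$.

A \emph{tree} is a nonempty set $T\subset(\om\times\om)^{<\om}$ closed under initial segments. We regard it as a graph with the edges $t\to_l t\w(l,k)$. Given trees $T_i$ and a set $J\subset\om$, we put
\begin{align*}
\Seq_i T_i&=\{\emptyset\}\cup\{(i,0)\w t\set i\in\om,\ t\in T_i\},\\
\Set_{i\in J}T_i&=\{\emptyset\}\cup\{(0,\langle i,k\rangle)\w t\set i\in J,\ k\in\om,\ t\in T_i\}.
\end{align*}
Two trees of the first form are isomorphic if and only if their $i$-th terms are isomorphic for every $i$. Two trees of the second form are isomorphic if and only if the same isomorphism types occur among their terms.
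\end{notation}

The following statement is proved in Section~\ref{S:trees}.

\begin{proposition}\label{P:diagonal}
For ordinals $\beta,\xi$ with $\beta+\xi\le2\xi$ and for $X\in2^\om$ there are trees $C(\beta,\xi,X)$, r.e.\ in $X$ uniformly in $\beta$, $\xi$, and $X$, with the following properties.
\begin{itemize}
\item[\upshape(a)] For fixed $\beta,\xi$, all the trees $C(\beta,\xi,X)$ with $X\not\le_T0^{(2\xi)}$ are isomorphic.
\item[\upshape(b)] If $X\not\le_T0^{(2\xi)}$, then no graph $\cG^\beta_e|x$ is isomorphic to $C(\beta,\xi,X)$.
\end{itemize}
\end{proposition}

Sections~\ref{S:types} and~\ref{S:Harrington} lead to the next statement.

\begin{proposition}\label{P:descent}
Let $\beta<\lambda$ and let $0=\delta_0<\delta_1<\dots$ be a recursive sequence of ordinals such that
\begin{equation}\label{E:ladder}
\sup_n(\beta+\delta_n)=\lambda\qquad\text{and}\qquad\delta_{n+1}+\om\le\beta+\delta_n\quad\text{for every }n\in\om.
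\end{equation}
If $\Spec(\cA)$ contains every degree outside $\cI_\lambda$, then $\cA$ has a copy recursive in $0^{(\beta)}$.
\end{proposition}

One of the two propositions always applies.

\begin{lemma}\label{L:ordinals}\hfil
\begin{enumerate}[\upshape(a)]
\item If $\lambda=\om$ or $\lambda=\om^\gamma$ with $\gamma$ limit, then for every $\beta<\lambda$ there is $\xi$ with $\beta+\xi\le2\xi<\lambda$.
\item Otherwise there are $\beta$ and $(\delta_n)$ as in Proposition~\ref{P:descent}.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\lambda=\om$, take $\xi=\beta$. If $\lambda=\om^\gamma$ with $\gamma$ limit, choose $0<\gamma'<\gamma$ with $\beta<\om^{\gamma'}$ and take $\xi=\om^{\gamma'}$. Then $\beta+\xi=\xi=2\xi$.

\medskip\noindent
(b) By the Cantor normal form, $\lambda=\lambda_0+\om^\gamma$, where $\gamma\ge1$ and either $\lambda_0\ge\om^\gamma$ or $\lambda_0=0$. In the first case let $\beta=\lambda_0$ and let $(\delta_n)$ increase recursively from $0$ to $\om^\gamma$. Then $\delta_{n+1}+\om\le\om^\gamma\le\beta$. In the second case $\gamma=\gamma'+1$ with $\gamma'\ge1$. Put $\mu=\om^{\gamma'}$, $\beta=\mu\cdot2$, and $\delta_n=\mu\cdot n$. Then $\delta_{n+1}+\om\le\mu\cdot(n+2)=\beta+\delta_n$. In both cases the supremum is $\lambda$.
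\end{proof}

\begin{proof}[{\bf Proof of Theorems~\ref{T:arith} and~\ref{T:limit}}]
Suppose first that $\lambda$ is as in Lemma~\ref{L:ordinals}(a). Let $(\beta_m)$ be a recursive sequence increasing to $\lambda$. By search we find a recursive sequence $(\xi_m)$ with $\beta_m+\xi_m\le2\xi_m<\lambda$. Put
\[
A(X)=\Seq_m C(\beta_m,\xi_m,X).
\]
This tree is infinite and uniformly r.e.\ in $X$. Enumerating it without repetitions, we compute a copy of it uniformly from $X$. By Proposition~\ref{P:diagonal}(a), the trees $A(X)$ with $\deg X\notin\cI_\lambda$ are all isomorphic to one structure $\cA$. So $\Spec(\cA)$ contains every degree outside $\cI_\lambda$, and one functional witnesses this.

If a degree in $\cI_\lambda$ computed a copy of $\cA$, this copy would be $\cG_e^{\beta_m}$ for some $m$ and $e$. Let $x$ be the vertex to which its root is joined by $\to_m$. Then $\cG_e^{\beta_m}|x$ contradicts Proposition~\ref{P:diagonal}(b). This proves one implication of Theorem~\ref{T:limit} and, for $\lambda=\om$, Theorem~\ref{T:arith}.

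For every other $\lambda$, Lemma~\ref{L:ordinals}(b) and Proposition~\ref{P:descent} show that a spectrum containing all degrees outside $\cI_\lambda$ also contains a degree from $\cI_\lambda$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{C:shift}}]
The degrees arithmetical in $0^{(\alpha)}$ form the set $\cI_{\alpha+\om}$. If $\alpha$ is finite, then $\alpha+\om=\om$. Otherwise $\alpha+\om$ is a sum of two smaller ordinals, so it is not a power of $\om$.
\end{proof}

\section{Turing jumps and category}\label{S:jumps}

\begin{notation}\label{N:ordinals}
We present the ordinals below $\om^{\lambda+1}$ by Cantor normal forms whose exponents are taken from a recursive well-ordering of type $\lambda+1$. The ordering, addition, the mapping $\xi\mapsto2\xi$, and the set of limit ordinals are then recursive. We fix a recursive function $a$ such that $(a(\xi,j))_{j\in\om}$ increases to $\xi$ for every limit $\xi$. We put $0^{(0)}=\emptyset$, $0^{(\xi+1)}=(0^{(\xi)})'$, and
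\[
0^{(\xi)}=\{\langle\zeta,n\rangle\set\zeta<\xi,\ n\in0^{(\zeta)}\}\qquad\text{for limit }\xi.
\]
These sets have the usual degrees. Let $\xi$ be limit and $\eta<\xi$. A computation with oracle $0^{(\xi)}$ is \emph{$\eta$-bounded} if it asks about no pair $\langle\zeta,n\rangle$ with $\eta<\zeta<\xi$.
\end{notation}

We use the recursion theorem, effective transfinite recursion, and the following standard facts (see \cite{AK,Sacks}).

\begin{fact}\label{F:jumps}\hfil
\begin{enumerate}[(a)]
\item We have $0^{(\eta)}\le_T0^{(\xi)}$ uniformly in $\eta\le\xi$.
\item There is a recursive function $g$ such that, for every set $Z$ and every $n$,
\[
n\in Z'''\Leftrightarrow\exists j\ \forall i\colon g(n,j,i)\in Z'.
\]
\item Uniformly in $Z$, $e$, and $s$, there are total $Z$-recursive functions $\tau_s$ such that $\lim_s\tau_s(h)=\Phi_e^{Z'}(h)$ whenever the right-hand side is defined.
\item Let $\xi$ be limit. Every halting computation with oracle $0^{(\xi)}$ is $\eta$-bounded for all sufficiently large $\eta<\xi$. The oracle $0^{(\eta)}$ can uniformly simulate a computation with oracle $0^{(\xi)}$ for as long as it is $\eta$-bounded. Consequently, there is a recursive function $g^*$ such that
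\[
n\in0^{(\xi+1)}\Leftrightarrow\exists j\colon g^*(\xi,n,j)\in0^{(2a(\xi,j)+1)}.
\]
\end{enumerate}
\end{fact}

\begin{definition}
Consider a relation on natural numbers and elements of $2^\om$ which depends on an ordinal $r$. We call it \emph{$r$-simple} if, for some fixed $k\in\om$, it is lightface $\Sigma^0_{2r+k}$ uniformly in $r$.
\end{definition}

Note that $2r+k<r+\om$. For $p\in2^{<\om}$ let $[p]=\{X\in2^\om\set p\preceq X\}$, where $\preceq$ means ``is an initial segment of''. We say that $X$ \emph{meets} a set of strings if some initial segment of $X$ belongs to it.

\begin{fact}\label{F:category}\hfil
\begin{enumerate}[(a)]
\item The $r$-simple relations are closed under Boolean operations, number quantifiers, and the quantifier ``for comeager many $G\in[p]$''.
\item An $r$-simple relation on natural numbers is recursive in $0^{(r+\om)}$, uniformly in $r$.
\item Let $B\subset2^\om$ be obtained from an $r$-simple relation by fixing $r$ and the number variables. Suppose that $X$ meets every dense set of strings recursive in $0^{(r+\om)}$. Then $X\in B$ if and only if $B$ is comeager in $[q]$ for some $q\preceq X$.
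\end{enumerate}
\end{fact}

These are weak forms of the usual complexity estimates and of the truth lemma for Cohen forcing (see \cite{Kechris73} and \cite[Chapter IV]{Sacks}). The statements on category follow by induction on recursive Borel codes, since $\bigcup_iB_i$ is nonmeager in $[p]$ if and only if some $B_i$ is comeager in some $[q]$ with $q\succeq p$.

\section{Construction of $C(\beta,\xi,X)$}\label{S:trees}

We first describe the idea. We code statements by pairs of r.e.\ trees, so that the two trees are non-isomorphic exactly when the statement holds. Each step of the coding adds two quantifiers to the statement. Telling the two trees apart inside an opponent's graph costs only one more jump of that graph per step. An opponent who starts $k$ jumps ahead has therefore lost this advantage after $k$ steps. From then on we can code statements about the opponent's own behavior.

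\subsection{Pairs of trees}

We put $m(\beta,\xi)=\max\{\beta+\xi,2\xi\}$.

\begin{lemma}\label{L:pairs}
There are trees $L(\xi,n)$ and $R(\xi,n)$, r.e.\ uniformly in $\xi$ and $n$, and sets $K(\beta,\xi)\subset\om^3$, r.e.\ in $0^{(m(\beta,\xi))}$ uniformly in $\beta$ and $\xi$, such that the following hold.
\begin{enumerate}[\upshape(a)]
\item $L(\xi,n)\not\cong R(\xi,n)$ if and only if $n\in0^{(2\xi+1)}$.
\item Let $n\in0^{(2\xi+1)}$. If $\cG^\beta_e|x\cong R(\xi,n)$, then $(n,e,x)\in K(\beta,\xi)$. If $\cG^\beta_e|x\cong L(\xi,n)$, then $(n,e,x)\notin K(\beta,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use effective transfinite recursion on $\xi$. All arrows below refer to $\cG^\beta_e$.

\medskip\noindent
\emph{The case $\xi=0$.} Let $L(0,n)=\{\emptyset\}$. Let $R(0,n)$ consist of the root and one further vertex if $n\in0'$, and of the root alone otherwise. Put $(n,e,x)$ in $K(\beta,0)$ if $x\to_ly$ for some $l,y$. Both (a) and (b) are clear.

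\medskip\noindent
\emph{The step from $\xi$ to $\xi+1$.} Fix $n$ and write $n_{ji}=g(n,j,i)$. Call $j$ \emph{critical} if $n_{ji}\in0^{(2\xi+1)}$ for every $i$. By Fact~\ref{F:jumps}(b), we have $n\in0^{(2\xi+3)}$ if and only if some $j$ is critical. For a finite set $s\subset\om$ let
\[
T_{j,s}=\Seq_i T_{j,s,i},\qquad\text{where}\quad
T_{j,s,i}=\begin{cases}R(\xi,n_{ji})&\text{if }i\in s,\\ L(\xi,n_{ji})&\text{if }i\notin s.\end{cases}
\]
With $s$ ranging over finite sets, we define
\[
L(\xi+1,n)=\Seq_j\Set_{s\ne\emptyset}T_{j,s},\qquad R(\xi+1,n)=\Seq_j\Set_{s}T_{j,s}.
\]
The $j$-th terms of these trees are isomorphic if and only if $T_{j,\emptyset}\cong T_{j,s}$ for some $s\ne\emptyset$. This happens if and only if $L(\xi,n_{ji})\cong R(\xi,n_{ji})$ for some $i$, that is, if and only if $j$ is not critical. So (a) holds.

Put $(n,e,x)$ in $K(\beta,\xi+1)$ if there are a critical $j$ and vertices $y,z$ such that $x\to_jy\to_0z$ and
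\begin{equation}\label{E:test}
\neg\,\exists i\ \exists z'\colon z\to_iz'\ \land\ (n_{ji},e,z')\in K(\beta,\xi).
\end{equation}
Criticality is decided by $0^{(2\xi+2)}$, and \eqref{E:test} is decided by $0^{(m(\beta,\xi)+1)}$. Both ordinals are at most $m(\beta,\xi+1)$. Hence $K(\beta,\xi+1)$ is r.e.\ in $0^{(m(\beta,\xi+1))}$.

Suppose that $j$ is critical and $\cG^\beta_e|z\cong T_{j,s}$. By (b) for $\xi$, condition \eqref{E:test} holds if and only if $s=\emptyset$. The term $T_{j,\emptyset}$ is used in $R(\xi+1,n)$ and is not used in $L(\xi+1,n)$. This gives (b).

\medskip\noindent
\emph{The case of limit $\xi$.} Now $2\xi=\xi$. Write $\xi_j=a(\xi,j)$ and $n_j=g^*(\xi,n,j)$, and define
\[
L(\xi,n)=\Seq_jL(\xi_j,n_j),\qquad R(\xi,n)=\Seq_jR(\xi_j,n_j).
\]
Put $(n,e,x)$ in $K(\beta,\xi)$ if there are $j,y$ with $n_j\in0^{(2\xi_j+1)}$, $x\to_jy$, and $(n_j,e,y)\in K(\beta,\xi_j)$. This set is r.e.\ in $0^{(m(\beta,\xi))}$ by Fact~\ref{F:jumps}(a). Statements (a) and (b) follow from Fact~\ref{F:jumps}(d) and the induction hypothesis.
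\end{proof}

\subsection{The diagonalization}

\begin{proof}[{\bf Proof of Proposition~\ref{P:diagonal}}]
Put $Z=0^{(2\xi)}$. Since $m(\beta,\xi)=2\xi$, the set $K(\beta,\xi)$ and the graphs $\cG_e^\beta$ are r.e.\ in $Z$. We identify binary strings with natural numbers, so that they can serve as labels of edges.

Fix $c=\langle e,x\rangle$. We define a set $V\subset2^{<\om}$ which is r.e.\ in $Z$. By the recursion theorem we may use an index of $V$ in its definition. Thus we have a recursive mapping $t\mapsto n_t$ such that
\[
t\in V\Leftrightarrow n_t\in Z'.
\]
To enumerate $V$, we first put $\emptyset$ in $V$. Then we search for $y,z$ with $x\to_cy\to_0z$ in $\cG^\beta_e$, and we keep the first pair found. Call a string $t$ \emph{accepted} if there is $z'$ with $z\to_tz'$ and $(n_t,e,z')\in K(\beta,\xi)$. We wait until $\emptyset$ is seen to be accepted and then set $t_0=\emptyset$. Whenever $t_k$ has been defined, we put both $t_k\w0$ and $t_k\w1$ in $V$. We then let $t_{k+1}$ be the first of these two strings seen to be accepted. If one of the searches never ends, nothing more is enumerated.

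In any case $V$ is closed under initial segments, and each of its elements has either two immediate successors in $V$ or none. Only the strings $t_k$ have successors. So $V$ has at most one infinite branch, and such a branch is recursive in $Z$.

For $P\in2^\om$ let
\[
S(P)=\Seq_tS_t,\qquad\text{where}\quad
S_t=\begin{cases}R(\xi,n_t)&\text{if }t\preceq P,\\ L(\xi,n_t)&\text{otherwise.}\end{cases}
\]
The tree $S(P)$ is uniformly r.e.\ in $P$; the oracle $Z$ is not needed for this. By Lemma~\ref{L:pairs}(a), its isomorphism type depends only on $\{t\in V\set t\preceq P\}$. We define
\[
C_c(X)=\Set_{t\in2^{<\om}}S(t\w X),\qquad C(\beta,\xi,X)=\Seq_cC_c(X).
\]
The recursion theorem is uniform in the parameters $\beta,\xi,c$, so these trees are uniformly r.e.\ in $X$.

\medskip\noindent
(a) Let $X\not\le_TZ$. No sequence $t\w X$ is a branch of $V$, so each of them extends a maximal element of $V$. That element determines the isomorphism type of $S(t\w X)$. Every maximal element $t$ of $V$ arises in this way, namely from $t\w X$. Hence the isomorphism type of $C_c(X)$ does not depend on $X$.

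\medskip\noindent
(b) Suppose that $X\not\le_TZ$ and $\cG^\beta_e|x\cong C(\beta,\xi,X)$. Consider the construction for $c=\langle e,x\rangle$. The search for $y,z$ succeeds, and $\cG^\beta_e|z\cong S(P)$ for some $P$ of the form $t\w X$. By Lemma~\ref{L:pairs}(b), an element of $V$ is accepted if and only if it is an initial segment of $P$. It follows by induction that $t_k$ is defined and equal to $P|k$ for every $k$. So $P\le_TZ$, and therefore $X\le_TZ$, a contradiction.
\end{proof}

\section{Codes of back-and-forth types}\label{S:types}

From now on $\cA$, $\beta$, and $(\delta_n)$ satisfy the assumptions of Proposition~\ref{P:descent}.

Tuples are finite, may be empty, and may contain repetitions. For tuples of equal length we write $(\cB,\bar a)\equiv_0(\cB',\bar b)$ if they satisfy the same atomic formulas, including equalities. For $r>0$ we write $(\cB,\bar a)\equiv_r(\cB',\bar b)$ if for every $s<r$ and every $\bar c$ there is $\bar d$ with $(\cB,\bar a\bar c)\equiv_s(\cB',\bar b\bar d)$, and symmetrically. These equivalence relations get finer as $r$ grows. They are preserved when both tuples are composed with the same mapping of indices.

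\begin{notation}
Let $\cM$ be the disjoint union of $\om$ copies of $\cA$, with a unary predicate for each copy. For a tuple $\bar a$ of $\cM$, let $\bar a^{[e]}$ be the subsequence of its entries lying in the $e$-th copy, regarded as a tuple of $\cA$.
\end{notation}

Extensions of tuples can be chosen in each copy separately. So induction on $r$ gives the following fact.

\begin{fact}\label{F:sum}
For tuples of $\cM$ of equal length, $\bar a\equiv_r\bar b$ if and only if corresponding entries lie in the same copies and $\bar a^{[e]}\equiv_r\bar b^{[e]}$ in $\cA$ for every $e$.
\end{fact}

\begin{definition}\label{D:types}
A \emph{type} $u$ consists of an ordinal $\rk u$ and an $\equiv_{\rk u}$-class of tuples of $\cM$. We write $\bar a\in u$ for membership in this class, and $|u|$ for the length of its members. A tuple \emph{satisfies} $u$ if it has an initial segment in $u$. For $s\le\rk u$, let $u|s$ be the type of rank $s$ containing the members of $u$.
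\begin{enumerate}[(a)]
\item A type $w$ \emph{extends} $u$ if $\rk w\ge\rk u$ and some (equivalently, every) member of $w$ satisfies $u$.
\item A type $v$ is \emph{admissible over} $u$ if $\rk v<\rk u$ and some member of $v$ satisfies $u$.
\end{enumerate}
\end{definition}

\begin{remark}\label{R:admissible}
If $v$ is admissible over $u$, then every member of $u$ is an initial segment of a member of $v$, by the definition of $\equiv_{\rk u}$. In particular, a type admissible over $u|s$ is admissible over $u$.
\end{remark}

Let $\cA_e^X$ be the structure on $\om$, in the language of $\cA$, whose relations are computed by $\Phi_e^X$. It exists when $\Phi_e^X$ is total with values in $\{0,1\}$. All but countably many $G\in2^\om$ compute a copy of $\cA$. So one of the analytic sets $\{G\set\cA_d^G\cong\cA\}$ is comeager in some $[p]$. Prefixing $p$ to the oracle, we may fix $d$ such that $\cA_d^G\cong\cA$ for comeager many $G\in2^\om$. Let $\cM^G$ be the structure on $\om\times\om$ obtained from $\cA_d^G$ in the way $\cM$ was obtained from $\cA$.

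\begin{definition}
A triple $(r,p,\bar a)$ is a \emph{code} of a type $u$ of rank $r$ if, for comeager many $G\in[p]$, we have $(\cM^G,\bar a)\equiv_r(\cM,\bar b)$, where $\bar b\in u$. For a type $w$ of rank $r$, $e\in\om$, and $\bar c\in\om^{<\om}$ we put
\[
B(e,\bar c,w)=\{X\in2^\om\set\cA_e^X\text{ exists and }(\cA_e^X,\bar c)\equiv_r(\cA,\bar b^{[e]})\},\qquad\text{where }\bar b\in w.
\]
By Fact~\ref{F:sum} this set does not depend on the choice of $\bar b$.
\end{definition}

If $(r,p,\bar a)$ codes $u$ and $s\le r$, then $(s,p,\bar a)$ codes $u|s$. We always use this code for $u|s$.

\begin{lemma}\label{L:codes}
Every type has a code, and the following relations are $r$-simple.
\begin{enumerate}[\upshape(a)]
\item The triple $(s,p,\bar a)$, where $s\le r$, is a code.
\item For given codes of types $u_1,\dots,u_k$ of ranks at most $r$ and given mappings $\pi_i\colon|u_i|\to\om$, there is a tuple $\bar b$ of $\cM$ with $\bar b\circ\pi_i\in u_i$ for all $i$.
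\item $X\in B(e,\bar c,w)$, where $w$ has rank $r$ and is given by a code.
\end{enumerate}
\end{lemma}

\begin{proof}
For a tuple $\bar b$ of $\cM$, the countably many Borel sets $\{G\set(\cM^G,\bar a)\equiv_r(\cM,\bar b)\}$ cover a comeager set. One of them is comeager in some $[p]$, and this gives a code.

By recursion on $r$, the relation ``$\cA_e^X$ and $\cA_{d}^G$ exist and $(\cA_e^X,\bar c)\equiv_r(\cA_d^G,\bar a)$'' is $\Pi^0_{2r+2}$ uniformly. The same holds for $(\cM^G,\bar a)\equiv_r(\cM^H,\bar a')$. Write $(p,\bar a)\approx_s(p',\bar a')$ if $(\cM^G,\bar a)\equiv_s(\cM^H,\bar a')$ holds for comeager many $H\in[p']$, for comeager many $G\in[p]$. For $s\le r$ this relation is $r$-simple by Fact~\ref{F:category}(a).

The triple $(s,p,\bar a)$ is a code if and only if $(p,\bar a)\approx_s(p,\bar a)$. For the nontrivial implication, fix one suitable $G$ with $\cM^G\cong\cM$. This proves (a). Two codes of rank $s$ code the same type if and only if they are related by $\approx_s$. So (b) holds for codes $(s_i,p_i,\bar a_i)$ if and only if there is a code $(r,p,\bar a)$ with $(p,\bar a\circ\pi_i)\approx_{s_i}(p_i,\bar a_i)$ for all $i$. Finally, let $(r,p,\bar a)$ code $w$. Then $X\in B(e,\bar c,w)$ if and only if $(\cA_e^X,\bar c)\equiv_r(\cA_d^G,\bar a^{[e]})$ for comeager many $G\in[p]$.
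\end{proof}

In the rest of the paper types are always given by codes. Both relations of Definition~\ref{D:types} are covered by Lemma~\ref{L:codes}(b).

\section{Harrington's construction}\label{S:Harrington}

\subsection{The games}

\begin{definition}
Let $\vec r=(r_n)$ be a nondecreasing sequence of nonzero ordinals and let $u_0$ be a type of rank $r_0$. The game $\Gamma(\vec r,u_0)$ is played as follows. In round $n\in\om$ the opponent plays a type $v_n$ admissible over $u_n$. We answer with a type $u_{n+1}$ of rank $r_{n+1}$ which extends both $u_n$ and $v_n$. If $\vec r$ is constant with value $r$, we write $\Gamma(r,u_0)$.

A \emph{strategy} is a partial function $\sigma$ prescribing $u_{n+1}=\sigma(v_0,\dots,v_n)$. It is \emph{correct} if it gives a legal answer whenever the opponent has played legally so far.

The \emph{diagram} $D(\rho)$ of an infinite run $\rho=(u_0,v_0,u_1,\dots)$ is the set $\bigcup_n|u_n|$ with the relations given by the atomic formulas true of the members of the types $u_n$. Equality of entries is treated as one of these relations.
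\end{definition}

\begin{definition}
A run $\rho=(u_0,v_0,\dots)$ is \emph{covered} by a run $\rho'=(u_0',v_0',\dots)$, possibly of another game, if there is an isomorphism of $D(\rho)$ onto $D(\rho')$ which is the identity on $|u_0|=|u_0'|$ and maps $|u_n|$ into $|u_n'|$ for every $n$. A strategy $\sigma$ is \emph{covered} by a strategy $\tau$ if every run following $\sigma$ is covered by a run following $\tau$. Both relations are transitive.
\end{definition}

\begin{remark}[basic idea of the construction]
In Subsection~\ref{SS:top} we define a strategy all of whose runs produce $\cA$. It needs the oracle $0^{(\beta+\delta_n)}$ in round $n$. We replace it by a strategy recursive in $0^{(\beta)}$ which is covered by it. One jump is removed by a finite injury argument, in which the elements created by wrong guesses are passed upwards as moves of the opponent. Infinitely many steps are combined by the copying principle of \cite{Harrington,HZ}: the $n$-th level takes one move directly from the top strategy and afterwards imitates the next level.
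\end{remark}

\subsection{One step}

\begin{lemma}\label{L:step}
Let $r\ge1$, let $u$ be a type of rank $r+2$, and let $\tau_s\colon\om^{<\om}\to\om$, $s\in\om$, be arbitrary total functions. There is a correct strategy $\sigma$ for $\Gamma(r,u|r)$ with the following properties.
\begin{enumerate}[\upshape(a)]
\item Its answer in round $s$ is computed uniformly from $r$, $u$, and the opponent's moves, with the oracles $0^{(r+\om)}$ and $\tau_0,\dots,\tau_s$.
\item If $\tau$ is a correct strategy for $\Gamma(r+2,u)$ and $\lim_s\tau_s(h)=\tau(h)$ on the domain of $\tau$, then $\sigma$ is covered by $\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
We denote the moves of $\Gamma(r,u|r)$ by $u_0=u|r,v_0,u_1,\dots$. After each round $s$ we keep a \emph{stack}. It consists of a legal position $(w_0,g_0,\dots,w_k,g_k)$ of $\Gamma(r+2,u)$, where $w_0=u$ and each $g_j$ has rank $r+1$, and of permutations $\pi_0\subset\dots\subset\pi_k$ of the sets $|g_0|,\dots,|g_k|$. We maintain the following condition:
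\begin{equation}\label{E:invariant}
\text{there is }\bar a\in u_{s+1}\text{ with }\bar a\circ\pi_k\in g_k.
\end{equation}
Such a tuple satisfies $\bar a\circ\pi_j\in g_j$ for every $j<k$ as well. Indeed, some member of $g_k$ satisfies $w_k$, and hence $g_j$. Since $\rk g_j=\rk g_k$, every member of $g_k$ satisfies $g_j$.

\medskip\noindent
\emph{Round $0$.} By Remark~\ref{R:admissible} there is $\bar a\in v_0$ which satisfies $u$. Let $g_0$ and $u_1$ be its types of ranks $r+1$ and $r$, and let $\pi_0$ be the identity.

\medskip\noindent
\emph{Round $s>0$.} Take $\bar a\in u_s$ given by \eqref{E:invariant} for the preceding round, and extend it to $\bar b\in v_s$ by Remark~\ref{R:admissible}. Let $j\le k$ be the least index such that $j=k$ or the code $w_{j+1}$ differs from $\tau_s(g_0,\dots,g_j)$. Remove from the stack everything with index greater than $j$, and put $w=\tau_s(g_0,\dots,g_j)$. Note that $\bar b\circ\pi_j\in g_j$.

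\smallskip\noindent
\emph{Case 1.} The number $w$ is not a code of a legal answer to $(w_0,g_0,\dots,w_j,g_j)$. We let $u_{s+1}$ be the type of $\bar b$ of rank $r$. This answer is legal, and \eqref{E:invariant} holds for the remaining stack.

\smallskip\noindent
\emph{Case 2.} The number $w$ is a code of a legal answer. Take $\bar c\in w$ and write $\bar c=\bar c_0\bar c_1$ with $\bar c_0\in g_j$. Since $\bar c_0\equiv_{r+1}\bar b\circ\pi_j$, there is $\bar b'$ with $(\bar c_0,\bar b')\equiv_r(\bar b\circ\pi_j,\bar b)$. Thus $\bar b'\equiv_r\bar b$ and $\bar b'\circ\pi_j=\bar c_0$. Put $\bar a'=\bar b'\bar c_1$. There is a permutation $\pi_{j+1}\supset\pi_j$ of the indices of $\bar a'$ such that $\bar a'\circ\pi_{j+1}$ begins with $\bar c$. We add to the stack $w_{j+1}=w$, the type $g_{j+1}$ of $\bar a'\circ\pi_{j+1}$ of rank $r+1$, and $\pi_{j+1}$. We let $u_{s+1}$ be the type of $\bar a'$ of rank $r$. Then $g_{j+1}$ is admissible over $w_{j+1}$, and \eqref{E:invariant} holds. The answer $u_{s+1}$ is legal because $\bar b'\equiv_r\bar b$.

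\medskip\noindent
(a) The tuples above serve only to show that suitable codes exist. The strategy itself searches for the first codes and permutations such that the answer is legal, the stack is changed as prescribed and is legal, \eqref{E:invariant} holds, and a newly added $g_i$ has the same length as the new answer. By Lemma~\ref{L:codes} and Fact~\ref{F:category}(b), the oracle $0^{(r+\om)}$ decides these conditions and distinguishes the two cases. Nothing else about the choices is used.

\medskip\noindent
(b) The entries with index $0$ are never removed. Suppose that from some round on the entries with indices at most $j$ are never removed, and that they form a position following $\tau$. For all large $s$ the value $\tau_s(g_0,\dots,g_j)$ is the legal answer $\tau(g_0,\dots,g_j)$. After one such round the stack contains this answer as $w_{j+1}$, and the entries with index $j+1$ are never removed afterwards. So the permanent entries form a run $\rho'=(w_0,g_0,w_1,\dots)$ following $\tau$.

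Let $t_j$ be the round in which the permanent $g_j$ was added. Then $0=t_0<t_1<\dots$ and $|g_j|=|u_{t_j+1}|$. By \eqref{E:invariant} for the rounds $t_j$, the mapping $\pi=\bigcup_j\pi_j$ is an isomorphism of $D(\rho')$ onto the diagram of our run. It is the identity on $|u|$. Since $j\le t_j$, its inverse maps $|u_{j+1}|$ into $|g_j|\subset|w_{j+1}|$. So $\rho'$ covers our run.
\end{proof}

\subsection{The inverse limit}

\begin{notation}
We put $O_\xi=0^{(\beta+\xi)}$ and $\xi^*=2\xi+2$. Note that $\xi^*+\om=\xi+\om$.
\end{notation}

\begin{definition}
Let $\eta<\xi$. A \emph{descent from $\xi$ to $\eta$} is a recursive function $F$ such that, for every type $u$ of rank $\xi^*$ and every $e\in\om$,
\begin{itemize}
\item[(D1)] $\Phi^{O_\eta}_{F(u,e)}$ is a correct strategy for $\Gamma(\eta^*,u|\eta^*)$, and
\item[(D2)] if $\Phi_e^{O_\xi}$ is a correct strategy for $\Gamma(\xi^*,u)$, then it covers $\Phi^{O_\eta}_{F(u,e)}$.
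\end{itemize}
\end{definition}

If $F$ is a descent from $\xi$ to $\zeta$ and $F'$ is a descent from $\zeta$ to $\eta$, then $(u,e)\mapsto F'(u|\zeta^*,F(u,e))$ is a descent from $\xi$ to $\eta$. Condition (D1) assumes nothing about $e$. This keeps the next argument from being circular.

\begin{lemma}\label{L:limit}
Let $\eta_0<\eta_1<\dots$ be a recursive sequence, and let $F_n$ be a descent from $\eta_{n+1}$ to $\eta_n$, uniformly in $n$. Let $\tau$ be a correct strategy for $\Gamma(\vec r,u_0)$, where $r_n\ge\eta_n^*$ for all $n$. Suppose that the answer of $\tau$ in round $n$ is computed with oracle $O_{\eta_n}$, uniformly in $n$. Then there is an $O_{\eta_0}$-recursive correct strategy for $\Gamma(\eta_0^*,u_0|\eta_0^*)$ which is covered by $\tau$. Its index depends recursively on $u_0$ and on indices of the data.
\end{lemma}

\begin{proof}
By the recursion theorem there is a recursive function $e$ such that, for each finite sequence $h=(u_0,v_0,\dots,v_{n-1},u_n)$, the function $\sigma_h=\Phi_{e(h)}^{O_{\eta_n}}$ acts as follows. Given the first move $v_n$ of the opponent, it computes
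\[
u_{n+1}=\tau(v_0,\dots,v_n),\qquad h'=h\w(v_n,u_{n+1}),
\]
and answers $u_{n+1}|\eta_n^*$. It treats the remaining rounds as a game starting from this answer, and in that game it follows the strategy
\begin{equation}\label{E:continuation}
\Phi^{O_{\eta_n}}_{F_n(u_{n+1}|\eta_{n+1}^*,\,e(h'))}.
\end{equation}

Let $h$ be a legal position following $\tau$. We check that $\sigma_h$ is correct for $\Gamma(\eta_n^*,u_n|\eta_n^*)$. A legal first move $v_n$ is admissible over $u_n$ by Remark~\ref{R:admissible}. So $u_{n+1}$ is defined and extends $u_n$ and $v_n$. As $\rk v_n<\eta_n^*$, the answer $u_{n+1}|\eta_n^*$ is legal. The later answers are legal by (D1). The same reasoning applies to $h'$. Hence, by (D2), the strategy \eqref{E:continuation} is covered by $\sigma_{h'}$.

We show that $\sigma_{h_0}$, where $h_0=(u_0)$, is covered by $\tau$. Let $\rho_0$ be a run following $\sigma_{h_0}$. Suppose that $\rho_n$ is a run following $\sigma_{h_n}$. Its first round determines $h_{n+1}=h_n'$. The rest of $\rho_n$ is covered by a run $\rho_{n+1}$ following $\sigma_{h_{n+1}}$, by means of an isomorphism $\psi_n\colon D(\rho_n)\to D(\rho_{n+1})$. The union $\rho=(u_0,v_0,u_1,\dots)$ of the positions $h_n$ is a run following $\tau$.

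Let $l(n,i)$ be the length of our type after $i$ rounds of $\rho_n$, so that $l(n,0)=|u_n|$. Then
\begin{itemize}
\item $\psi_n$ is the identity on $|u_{n+1}|$,
\item $\psi_n$ maps $l(n,i+1)$ into $l(n+1,i)$ for every $i$, and
\item $D(\rho_n)$ and $D(\rho)$ agree on $|u_n|$.
\end{itemize}
Put $\Psi_n=\psi_{n-1}\circ\dots\circ\psi_0$, with $\Psi_0$ the identity. By the second property, $\Psi_n$ maps $l(0,n)$ into $|u_n|$. By the first, $\Psi_k(x)=\Psi_n(x)$ whenever $k\ge n$ and $\Psi_n(x)<|u_n|$. So the pointwise limit $\Psi$ of the mappings $\Psi_n$ exists. By the third property it is an embedding of $D(\rho_0)$ into $D(\rho)$. It is onto, since every $y<|u_n|$ equals $\Psi(\Psi_n^{-1}(y))$. Finally, $\Psi$ is the identity on $|u_0|$ and maps $l(0,n)$ into $|u_n|$. Thus $\rho$ covers $\rho_0$.
\end{proof}

\begin{lemma}\label{L:descents}
Uniformly in $\eta<\xi$ with $\xi+\om\le\beta+\eta$, there is a descent from $\xi$ to $\eta$.
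\end{lemma}

\begin{proof}
We use effective transfinite recursion on $\xi$. The assumed inequality passes to all pairs $\eta'<\xi'$ in $[\eta,\xi]$. It also ensures that $O_\eta$ computes $0^{(\xi+\om)}$, which is the oracle required in both applications of Lemma~\ref{L:step} below.

Let $\xi=\zeta+1$. Then $\xi^*=\zeta^*+2$ and $O_\xi=O_\zeta'$. Given $u$ and $e$, take the $O_\zeta$-recursive approximations $\tau_s$ of $\Phi_e^{O_\xi}$ from Fact~\ref{F:jumps}(c). Lemma~\ref{L:step} with $r=\zeta^*$ gives a descent from $\xi$ to $\zeta$. If $\eta<\zeta$, we compose it with a descent from $\zeta$ to $\eta$.

Let $\xi$ be limit, so that $\xi^*=\xi+2$. Choose recursively a sequence $\eta=\eta_0<\eta_1<\dots$ with limit $\xi$. Given $u$ and $e$, let $\tau_s(h)=\Phi_e^{O_\xi}(h)$ if this computation halts within $s$ steps and is $(\beta+\eta_s)$-bounded, and let $\tau_s(h)=0$ otherwise. By Fact~\ref{F:jumps}(d), $\tau_s$ is uniformly recursive in $O_{\eta_s}$, and $(\tau_s)$ converges to $\Phi_e^{O_\xi}$ on the domain of the latter.

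Lemma~\ref{L:step} with $r=\xi$ gives a correct strategy $\sigma'$ for $\Gamma(\xi,u|\xi)$ whose answer in round $s$ is computed with oracle $O_{\eta_s}$. The induction hypothesis gives descents from $\eta_{n+1}$ to $\eta_n$, and we have $\xi\ge\eta_n^*$. So Lemma~\ref{L:limit} gives an index $F(u,e)$ of an $O_\eta$-recursive correct strategy for $\Gamma(\eta^*,u|\eta^*)$ which is covered by $\sigma'$. This proves (D1). If $\Phi_e^{O_\xi}$ is correct, then it covers $\sigma'$, and (D2) follows.
\end{proof}

\subsection{The top strategy -- proof of Proposition~\ref{P:descent}}\label{SS:top}

Put $r_n=\delta_n^*$, and let $u_0$ be the type of the empty tuple of rank $r_0=2$. We define a strategy $\tau$ for $\Gamma(\vec r,u_0)$. Along a run it builds a generic set $X$ and tries to make the $e$-th copy in the diagram isomorphic to $\cA_e^X$, for all $e$ at once.

Before round $n$ the strategy has a string $q_n$, a set $E_n\subset n$, and tuples $\bar c_{e,n}\in\om^{<\om}$ for $e\in E_n$, such that
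\begin{equation}\label{E:forced}
B(e,\bar c_{e,n},u_n)\text{ is comeager in }[q_n]\text{ for every }e\in E_n.
\end{equation}
We start with $q_0=\emptyset$ and $E_0=\emptyset$. By $\bar c_{n,n}$ we mean the empty tuple.

Let the opponent play $v_n$. Call a set $E\subset E_n\cup\{n\}$ \emph{feasible} if there are a string $q\succeq q_n$, a legal answer $w$, and tuples $\bar c_e\succeq\bar c_{e,n}$, $e\in E$, such that, for every $e\in E$,
\begin{itemize}
\item all the numbers $0,\dots,n$ occur in $\bar c_e$, and
\item $B(e,\bar c_e,w)$ is comeager in $[q]$.
\end{itemize}
The empty set is feasible, since a member of $v_n$ satisfying $u_n$ provides a legal answer. Let $E_{n+1}$ be the first feasible set which is maximal under inclusion, and take the first witnesses $q$, $w$, $\bar c_e$ for it. We answer $u_{n+1}=w$ and put $\bar c_{e,n+1}=\bar c_e$. Then we go through all pairs $i,k<n$. For each of them we extend the current string, if possible, to a member of the $i$-th set of strings r.e.\ in $O_{\delta_k}$. Appending $0$ to the result, we obtain $q_{n+1}$.

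Feasibility and its witnesses are $r_{n+1}$-simple by Lemma~\ref{L:codes} and Fact~\ref{F:category}(a). By \eqref{E:ladder} we have $r_{n+1}+\om=\delta_{n+1}+\om\le\beta+\delta_n$. Moreover, $O_{\delta_n}$ computes $O_{\delta_k}'$ for $k<n$. Hence $\tau$ is a correct strategy whose answer in round $n$ is computed with oracle $O_{\delta_n}$, uniformly in $n$.

\begin{claim}
For every run $\rho$ following $\tau$ there is $e$ such that the $e$-th copy in $D(\rho)$, taken modulo its equality relation, is isomorphic to $\cA$.
\end{claim}

\begin{proof}[Proof of Claim]
The set $X=\bigcup_nq_n$ meets every dense set of strings which is r.e.\ in some $O_{\delta_k}$. Therefore Fact~\ref{F:category}(c) applies to $X$ and to all sets $B(e,\bar c,w)$ with $w$ of some rank $r_n$. Also, $X$ is recursive in no $O_{\delta_k}$, so $\deg X\notin\cI_\lambda$ by \eqref{E:ladder}. By the assumption on $\cA$ there are $e$ and an isomorphism $f\colon\cA_e^X\to\cA$.

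We show that $e\in E_n$ for all $n>e$. Otherwise there is $n$ with $e\in E_n\cup\{n\}$ and $e\notin E_{n+1}$. Take $\bar a\in u_{n+1}$, and let $\bar a_0\in u_n$ and $\bar a_1\in v_n$ be its initial segments. There is a tuple $\bar d_0\succeq\bar c_{e,n}$ with
\[
f(\bar d_0)\equiv_{r_n}\bar a_0^{[e]}.
\]
Indeed, if $e=n$, take $\bar d_0=f^{-1}(\bar a_0^{[e]})$. If $e\in E_n$, take $\bar d_0=\bar c_{e,n}$ and use \eqref{E:forced} and Fact~\ref{F:category}(c). Since $\rk v_n<r_n$, there is $\bar d_1\succeq\bar d_0$ with $f(\bar d_1)\equiv_{\rk v_n}\bar a_1^{[e]}$. Extend $\bar d_1$ to a tuple $\bar d$ which is at least as long as $\bar a^{[e]}$ and contains $0,\dots,n$.

Place $f(\bar d)$ in the $e$-th copy of $\cM$. Replace the entries of $\bar a$ lying in that copy, in order, by the first entries of $f(\bar d)$, and append the remaining entries of $f(\bar d)$. Let $w$ be the type of rank $r_{n+1}$ of the resulting tuple. By Fact~\ref{F:sum}, $w$ extends $u_n$ and $v_n$, so it is a legal answer in round $n$. The other copies were not changed, so
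\[
B(e',\bar c_{e',n+1},w)=B(e',\bar c_{e',n+1},u_{n+1})\qquad\text{for }e'\in E_{n+1}.
\]
Moreover, $X\in B(e,\bar d,w)$. By Fact~\ref{F:category}(c), this set is comeager in some $[q]$ with $q_{n+1}\preceq q\preceq X$. Thus $E_{n+1}\cup\{e\}$ is feasible in round $n$, which contradicts the maximality of $E_{n+1}$.

Consequently, the tuples $\bar c_{e,n}$, $n>e$, are defined, and their union $c$ maps $\om$ onto $\om$. By \eqref{E:forced} and Fact~\ref{F:category}(c), the tuple $\bar c_{e,n}$ satisfies in $\cA_e^X$ the same atomic formulas as $\bar b^{[e]}$ does in $\cA$, where $\bar b\in u_n$. Send the $i$-th element of the $e$-th copy in $D(\rho)$ to $c(i)$. This induces an isomorphism of the quotient onto $\cA_e^X\cong\cA$.
\end{proof}

By \eqref{E:ladder} and Lemma~\ref{L:descents} there are descents from $\delta_{n+1}$ to $\delta_n$, uniformly in $n$. Lemma~\ref{L:limit} gives a correct strategy $\sigma$ for $\Gamma(2,u_0)$ which is recursive in $O_0=0^{(\beta)}$ and is covered by $\tau$. Let the opponent always play our last type restricted to rank $0$. The resulting run $\rho_0$ following $\sigma$ is recursive in $0^{(\beta)}$. We have $\beta\ge\om$ by \eqref{E:ladder}, and $0^{(\om)}$ decides from a code which atomic formulas hold in the coded type. So the relations of $D(\rho_0)$ are uniformly recursive in $0^{(\beta)}$.

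The diagram $D(\rho_0)$ is isomorphic to the diagram of a run following $\tau$. By the Claim, one of its copies is isomorphic to $\cA$ modulo the equality relation. Choosing the least element of each equivalence class in that copy, we obtain a copy of $\cA$ recursive in $0^{(\beta)}$. This proves Proposition~\ref{P:descent}. \qed

\end{document}
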